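\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\rect}{\operatorname{rect}}
\newcommand{\tri}{\operatorname{tri}}
\newcommand{\free}{\operatorname{free}}
\newcommand{\IP}{\mathrm{IP}}

\begin{document}

\title{Dag-like lifting with low-discrepancy gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a search problem on $n$ bits that has (resolution) width $w$, and replace each bit by the output of a two-party gadget. We prove that if the gadget has discrepancy $2^{-\Delta}$ under some product distribution, where $\Delta\ge C\log n$, then every dag-like protocol for the composed problem has size $2^{\Omega(\Delta w)}$. This holds also for the protocols that capture cutting planes and monotone real circuits. Earlier theorems of this kind relied on the index gadget. For inner product on $b=\Theta(\log n)$ bits, with a large enough constant, we obtain the tight answer $2^{\Theta(bw)}$.
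\end{abstract}

\section{Introduction}\label{sec:intro}

Let $S\subseteq\{0,1\}^n\times\mathcal O$ be a search problem in which every input has a solution, and let $g:\mathcal X\times\mathcal Y\to\{0,1\}$ be a function on a finite domain, called the gadget. In the composed problem $S\circ g^n$, Alice holds $x\in\mathcal X^n$, Bob holds $y\in\mathcal Y^n$, and they need a solution of $S$ for the string
\[
g^n(x,y)=(g(x_1,y_1),\ldots,g(x_n,y_n)).
\]
Suppose that $S$ cannot be solved by querying bits while remembering only a few answers at a time. For which gadgets does it follow that every dag-like protocol for $S\circ g^n$ is large? In particular, does inner product on $O(\log n)$ bits suffice, as it does for ordinary protocols? (Throughout, $\log$ is the binary logarithm.)

To make the question precise we use the definitions of Garg, G\"o\"os, Kamath and Sokolov~\cite{GGKS}. A \emph{dag solving a search problem} is a rooted directed acyclic graph of out-degree at most two, with a set of inputs attached to each node, such that:
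\begin{itemize}
\item the set at the root contains all inputs;
\item the set at an inner node is contained in the union of the sets at its children;
\item each leaf is labeled by a solution that is valid for all inputs in its set.
\end{itemize}
Its size is the number of nodes, and its depth is the length of a longest path. A dag for $S$ has \emph{width} at most $w$ if all its sets are subcubes that fix at most $w$ bits, and $w(S)$ is the least such $w$. If $S$ asks for a falsified clause of an unsatisfiable CNF formula, then $w(S)$ is the resolution width of the formula.

For a two-party problem, $\rect(\cdot)$ is the least size of a dag whose sets are rectangles $X\times Y$. Similarly, $\tri(\cdot)$ is the least size of a dag whose sets are \emph{triangles}, that is, sets $\{(x,y):t_A(x)<t_B(y)\}$ with $t_A,t_B$ arbitrary real functions. Rectangles are triangles, so $\tri\le\rect$.

There is an obvious way to solve $S\circ g^n$. The players follow a narrow dag for $S$, and whenever it remembers the $i$th bit, they remember the pair $(x_i,y_i)$. For a gadget on $b\ge\log n$ bits per player this gives size $2^{O(b\,w(S))}$. We show that for inner product nothing is substantially better.

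Say that $g$ has \emph{discrepancy at most $\delta$} if there are distributions $\mu$ on $\mathcal X$ and $\nu$ on $\mathcal Y$ such that
\[
\Big|\sum_{u\in U,\,v\in V}\mu(u)\nu(v)(-1)^{g(u,v)}\Big|\le\delta
\qquad\text{for all }U\subseteq\mathcal X,\ V\subseteq\mathcal Y .
\]
Small discrepancy is the only property of the gadget that we need.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all $n\ge2$. If $g$ has discrepancy at most $2^{-\Delta}$, where $\Delta\ge C\log n$, then every search problem $S$ on $n$ bits satisfies
\[
\rect(S\circ g^n)\ \ge\ \tri(S\circ g^n)\ \ge\ 2^{\Delta\, w(S)/3000}.
\]
\end{thm}

Section~\ref{sec:upper} contains the simple upper bound. Theorem~\ref{thm:main} is proved in Section~\ref{sec:lower}, in a form that also preserves depth (Theorem~\ref{thm:quant}). The consequences for inner product and for cutting planes are in Section~\ref{sec:ip}. We have not optimized the constants.

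Two questions are left open here. Can the condition $\Delta\ge C\log n$ be weakened to $\Delta\ge C$? And is small discrepancy under a non-product distribution enough?

\begin{remark}\label{rem:idea}
Here is the difficulty with short gadgets. The method of~\cite{GGKS} cuts the set at each node into pieces, by fixing blocks whose values are too predictable. Pieces with many fixed blocks are discarded, and it is essential that they fit into few rows and columns. With the index gadget only Alice fixes blocks. With a short gadget both players must do so, and each choice of values by one of them produces new bad pieces for the other. If blocks take $m$ values, and a fixed block takes one of about $\kappa_A$ likely values for Alice and $\kappa_B$ for Bob, then a union bound needs $\kappa_A\kappa_B<m$. But inner product is constant on pairs of orthogonal subspaces, whose sizes multiply to $m$. We escape this conflict by first passing to a small random submatrix of the gadget, which stays pseudorandom well below that threshold.
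\end{remark}

\subsection{Related work}

Dags of rectangles were introduced by Razborov~\cite{Razborov} and simplified by Pudl\'ak~\cite{Pudlak} and Sokolov~\cite{Sokolov17}. They characterize monotone circuit size. Dags of triangles do the same for monotone real circuits~\cite{HP18}, and they simulate cutting planes proofs. Garg et al.~\cite{GGKS} proved that width lifts to size in both models when $g$ is the index gadget, in which Bob holds $n^{O(1)}$ bits and Alice points at one of them. Lovett, Meka, Mertz, Pitassi and Zhang~\cite{LMMPZ} reduced Bob's input to $n^{1+\varepsilon}$ bits, and sharper versions appear in~\cite{dRFJNP,dRV}. To our knowledge, all previous theorems of this generality use the index gadget on at least $w(S)$ bits. They apply to inner product only when it is long enough to contain such a gadget. For particular formulas there are also direct lower bounds for dags of triangles~\cite{HP17,FPPR,Sokolov24,dREGJR}.

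For ordinary, tree-like protocols much more was known. The theorem of Raz and McKenzie~\cite{RM} for the index gadget was extended to inner product on $O(\log n)$ bits in~\cite{CKLM,WYY}. Chattopadhyay, Filmus, Koroth, Meir and Pitassi~\cite{CFKMP} asked which gadgets admit lifting, and treated those whose discrepancy is exponentially small in their length. Manor and Meir~\cite{MM} treated all gadgets with $\Delta\ge C\log n$. Theorem~\ref{thm:main} gives dag-like lifting for this same class.

Several parts of our proof come from these works and their predecessors. Discarding rows and columns from the leaves upward, and looking for structured rectangles inside triangles, are from~\cite{GGKS}. Blockwise density and its restoration are from~\cite{GLMWZ,GPW}. Our simulation of a protocol follows~\cite{CFKMP}, and Lemma~\ref{lem:safe} is a low-entropy counterpart of the lemma on recoverable values in~\cite{MM}. Passing to a quadrant of a rectangle is a device of~\cite{BEGJ}, and the moment argument of Lemma~\ref{lem:bilinear} is of the kind used for two-source extractors by Raz~\cite{Raz}. The new ingredients are Theorem~\ref{thm:route} and the reduction to a submatrix that makes it usable. The proof of Theorem~\ref{thm:main} below is self-contained.

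\section{Upper bounds}\label{sec:upper}

We record the standard construction mentioned in the introduction.

\begin{lemma}\label{lem:upper}
If $n\ge2$, $b\ge\log n$ and $\mathcal X=\mathcal Y=\{0,1\}^b$, then $\rect(S\circ g^n)\le 2^{7b\,w(S)}$.
\end{lemma}

\begin{proof}
Let $w=w(S)$. If $w=0$ then one node suffices, so let $w\ge1$. Take a dag of width $w$, ordered so that children precede parents. We may assume that no subcube occurs twice, by keeping only its first occurrence.

For every node, with fixed coordinates $I$, and every value of $(x_I,y_I)$ that produces its fixed bits, create the rectangle of all inputs with this value. There are at most $(n+1)^w2^{2bw}$ such rectangles. If a subcube is covered by two subcubes, then it lies in one of them, or there is a coordinate $i$ that splits it into halves lying in one each. In the first case we link each of its rectangles to the appropriate rectangle of the child. In the second case we do so after branching on the $2b$ bits of $(x_i,y_i)$. The total size is at most $(n+1)^w2^{2bw}2^{2b+1}\le2^{7bw}$.
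\end{proof}

\begin{remark}
In Theorem~\ref{thm:main}, $\Delta$ cannot be replaced by the deterministic communication complexity of $g$. If $g$ compares two $b$-bit integers and $S$ asks for the first bit, then $w(S)=1$, while $\tri(S\circ g^n)\le3$ for every $b$.
\end{remark}

\section{Lower bounds}\label{sec:lower}

Fix $n$, $g$ and $\Delta$ as in Theorem~\ref{thm:main}, and an integer $d\ge0$. Put
\[
q=\lfloor2^{\Delta/215}\rfloor,\qquad m=q^{48},\qquad \kappa_A=q^{13},\qquad \kappa_B=q^{32},\qquad \theta=q^{-50d-3}.
\]
If $C$ is large enough, then $q\ge2^{\Delta/216}\ge n^{10}$, and $q$ exceeds any given absolute constant. We use this freely. Note that $\kappa_A\kappa_B=m/q^3$.

We shall work with gadgets on $[m]\times[m]$. The \emph{density} of $X\subseteq[m]^n$ is $|X|/m^n$. For a partial assignment $\rho\in\{0,1,*\}^n$, let $\free(\rho)$ be the set of its stars and $|\rho|$ the number of its other coordinates. A rectangle \emph{agrees with} $\rho$ if the gadget outputs extend $\rho$ at each of its points.

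\begin{definition}\label{def:slack}
Let $X\subseteq[m]^n$ be a nonempty set of inputs of player $P\in\{A,B\}$. It has \emph{slack $j$} on $F\subseteq[n]$ if a uniform $x\in X$ satisfies
\[
\P(x_I=\alpha)\le(q^j/\kappa_P)^{|I|}\qquad\text{for all }I\subseteq F,\ \alpha\in[m]^I .
\]
A rectangle is \emph{$\rho$-structured} if it agrees with $\rho$, and each of its sides consists of at least half of the elements of some set that has density at least $\theta$ and slack $0$ on $\free(\rho)$.
\end{definition}

Slack $j$ implies slack $j+1$. A subset that keeps at least a $1/q$ fraction of a set of slack $0$ has slack $1$.

Slack $0$ can always be reached by fixing coordinates. Given a nonempty $X$ and a set $F$, choose a maximal $I\subseteq F$ for which some $\alpha$ has $\P(x_I=\alpha)\ge\kappa_P^{-|I|}$. (The empty set qualifies.) We call $\{x\in X:x_I=\alpha\}$ the \emph{core} of $X$ on $F$, with ties broken in some fixed way, and we say that it \emph{fixes} $I$. By maximality, the core has slack $0$ on $F\setminus I$.

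The proof rests on two statements. The first says that, after a few rows and columns are removed, a short protocol leads from any point of a triangle to a structured rectangle inside that triangle.

\begin{thm}\label{thm:route}
Fix any gadget on $[m]\times[m]$, a triangle $T\subseteq[m]^n\times[m]^n$, and sets $X,Y\subseteq[m]^n$. One can remove sets of density at most $3q^{-2d-2}$ from $X$ and from $Y$ so that the remaining rectangle $X'\times Y'$ has a deterministic protocol with the following properties.
\begin{itemize}
\item The players alternate, they send at most $2d+2$ messages, and the protocol tree has at most $q^{48d+1}$ leaves.
\item Each leaf is labeled by a partial assignment $\rho$ with $|\rho|\le2d$, and the rectangle of inputs reaching the leaf agrees with $\rho$.
\item If a point of $T$ reaches a leaf labeled $\rho$, then $T\cap(X\times Y)$ contains a $\rho$-structured rectangle.
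\end{itemize}
\end{thm}

The second statement concerns the gadget. Let $X$ and $Y$ be sets of inputs of different players, in either order. Call $x\in X$ \emph{safe} for $Y$ on $F$ if for every $I\subseteq F$ and $z\in\{0,1\}^I$ there is a set $Y'\subseteq Y$ such that
\begin{itemize}
\item for every $y\in Y'$, the gadget outputs of $x$ and $y$ on $I$ are equal to $z$;
\item $|Y'|\ge2^{-|I|-2}|Y|$, and $Y'$ has slack $2$ on $F\setminus I$.
\end{itemize}

\begin{lemma}\label{lem:safe}
There are $u_1,\ldots,u_m\in\mathcal X$ and $v_1,\ldots,v_m\in\mathcal Y$ such that the gadget $(a,a')\mapsto g(u_a,v_{a'})$ has the following property. If $X$ and $Y$ belong to different players, $X$ has slack $2$ on $F$, and $Y$ has slack $1$ on $F$, then at least half of the elements of $X$ are safe for $Y$ on $F$. In particular, every string in $\{0,1\}^F$ occurs as the gadget outputs on $F$ of some $x\in X$ and $y\in Y$.
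\end{lemma}

These two statements are proved in Sections~\ref{sec:route} and~\ref{sec:safe}. We first deduce from them the following more precise form of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:quant}
If $S\circ g^n$ is solved by a dag of triangles of size $s\le q^{2d+2}/6$ and depth $h$, then $S$ is solved by a dag of width at most $12d$ and depth at most $(10d+1)h$.
\end{thm}

\begin{proof}
Pull the dag back along the maps $a\mapsto u_a$ and $a'\mapsto v_{a'}$ of Lemma~\ref{lem:safe}, applied in every coordinate. Preimages of triangles are triangles, so we may assume that $g$ is itself the gadget on $[m]\times[m]$ given by that lemma.

Number the nodes $1,\ldots,s$ so that children precede parents and the root is last. Let $T_i$ be the triangle at node $i$. Starting with $X_1=Y_1=[m]^n$, apply Theorem~\ref{thm:route} to $T_i,X_i,Y_i$ for $i=1,\ldots,s$ in turn. Denote the remaining rectangle by $X_{i+1}\times Y_{i+1}$ and the protocol on it by $\Pi_i$.

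Call $(i,\rho)$ a \emph{state} if $|\rho|\le2d$ and $T_i\cap(X_i\times Y_i)$ contains a $\rho$-structured rectangle. The new dag has a node for each state $(i,\rho)$, whose set is the subcube of extensions of $\rho$.

\medskip\noindent\textbf{The root and the leaves.}
Since $3sq^{-2d-2}\le1/2$, both $X_s$ and $Y_s$ have density at least $1/2$. The set $[m]^n$ has slack $0$ for either player, so $(s,*^n)$ is a state. It is the new root.

Suppose that $(i,\rho)$ is a state and $i$ is a leaf. Both sides of a $\rho$-structured rectangle have slack $1$ on $\free(\rho)$. By Lemma~\ref{lem:safe}, every extension of $\rho$ equals $g^n(x,y)$ for some $(x,y)\in T_i$. So the solution at node $i$ is valid for all extensions of $\rho$, and we make $(i,\rho)$ a leaf with this solution.

\medskip\noindent\textbf{Choosing a child.}
Now let $(i,\rho)$ be a state where $i$ has children $j$ and $j'$, possibly equal. Take a $\rho$-structured rectangle in $T_i\cap(X_i\times Y_i)$. Write $T_j=\{(x,y):t_A(x)<t_B(y)\}$, and let $c_A$ and $c_B$ be medians of $t_A$ and $t_B$ on the two sides of this rectangle. If $c_A<c_B$, then its quadrant $\{t_A\le c_A\}\times\{t_B\ge c_B\}$ lies in $T_j$. Otherwise its quadrant $\{t_A\ge c_A\}\times\{t_B\le c_B\}$ misses $T_j$, and so lies in $T_{j'}$.

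After renaming the children, we have a rectangle
\[
R\subseteq T_j\cap(X_i\times Y_i)\subseteq T_j\cap(X_{j+1}\times Y_{j+1})
\]
that agrees with $\rho$, and whose sides have density at least $\theta/4$ and slack $1$ on $\free(\rho)$. In particular, $\Pi_j$ is defined on $R$.

\medskip\noindent\textbf{Simulating the protocol of the child.}
We describe a decision tree that queries an unknown extension $z$ of $\rho$. It keeps a node $p$ of $\Pi_j$, the partial assignment $\tau$ that consists of $\rho$ and the answers so far, and a subrectangle of $R$. This subrectangle agrees with $\tau$, and all its points pass through $p$. On $\free(\tau)$, the side of the player whose turn it is has slack $2$, and the other side has slack $1$. These conditions hold at the start, with $p$ the root, $\tau=\rho$, and the rectangle $R$.

Let $\ell(p)$ be the number of leaves below $p$. While $p$ is not a leaf, do the following, where $X$ is the side of the speaker, $Y$ is the other side, and $F=\free(\tau)$.
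\begin{enumerate}
\item Delete the elements of $X$ that are not safe for $Y$ on $F$. At least half of $X$ remains.
\item Move to a child $p'$ of $p$ whose message is sent by at least an $\ell(p')/\ell(p)$ fraction of $X$, and keep only these elements. Such a child exists because these ratios sum to $1$.
\item Replace $X$ by its core on $F$. Let $I$ be the set that the core fixes. Query $z_I$ and add the answers to $\tau$.
\item Take any $x\in X$, and replace $Y$ by the set $Y'$ that the safety of $x$ provides for $I$ and $z_I$.
\end{enumerate}
All elements of the core coincide on $I$, so the new rectangle agrees with the new $\tau$. The speaker now has slack $0$, and the other player, whose turn is next, has slack $2$. Thus the conditions are maintained.

To count the queries, let $Q$ be their number so far, and let $\Psi$ be $m^Q$ times the product of the densities of the two sides. Each queried coordinate is constant on one of the sides, so $\Psi\le1$. Initially $\Psi\ge\theta^2/16$. One pass through the four steps multiplies $\Psi$ by at least
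\[
\frac12\cdot\frac{\ell(p')}{\ell(p)}\cdot\kappa_B^{-|I|}\cdot2^{-|I|-2}\cdot m^{|I|}
\ \ge\ \frac18\cdot\frac{\ell(p')}{\ell(p)}\cdot q^{15|I|}.
\]
There are at most $2d+2$ passes, and the ratios telescope. Hence at the end
\[
q^{15Q}\ \le\ 16\,\theta^{-2}\cdot8^{2d+2}\cdot q^{48d+1}\ \le\ q^{149d+8}.
\]
Since $Q$ is an integer, $Q\le10d$.

Suppose that the simulation ends at a leaf of $\Pi_j$ with label $\rho'$. The final rectangle is nonempty and lies in $T_j$, so $(j,\rho')$ is a state by Theorem~\ref{thm:route}. This rectangle agrees with $\rho'$, and by Lemma~\ref{lem:safe} every extension of $\tau$ occurs on it. Therefore $\tau$ extends $\rho'$.

We attach the decision tree to the node $(i,\rho)$, give each of its nodes the subcube defined by $\rho$ and the answers so far, and link each of its leaves to the corresponding state $(j,\rho')$. As $j<i$, the resulting graph is acyclic. It solves $S$, its width is at most $2d+10d$, and its depth is at most $(10d+1)h$.
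\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $w=w(S)\ge1$. Take $d=\lceil w/12\rceil-1$, so that $12d<w$. Theorem~\ref{thm:quant} gives
\[
\tri(S\circ g^n)>q^{2d+2}/6\ge q^{d+1}\ge2^{\Delta w/(216\cdot12)}\ge 2^{\Delta w/3000}.\qedhere
\]
\end{proof}

\subsection{Finding structured rectangles: a counting argument}\label{sec:route}

Here we prove Theorem~\ref{thm:route}. Write $T=\{(x,y):t_A(x)<t_B(y)\}$. Order Alice's inputs by increasing $t_A$ and Bob's by decreasing $t_B$, breaking ties arbitrarily. Then
\begin{equation}\label{eq:down}
(x,y)\in T,\quad x'\preceq x,\quad y'\preceq y\qquad\Longrightarrow\qquad(x',y')\in T.
\end{equation}
The \emph{upper half} of a set $W$ consists of its last $\lceil|W|/2\rceil$ elements. If $x$ is in the upper half of $W$, then at least half of the elements $x'\in W$ satisfy $x'\preceq x$.

To \emph{decompose} a set $Z$ of inputs of player $P$ on $F$, repeat the following for $j=1,2,\ldots$ until nothing remains: let $W_j$ be the core on $F$ of what remains of $Z$, and remove the upper half of $W_j$. Let $I_j$ be the set that $W_j$ fixes, and $\alpha_j$ the value to which it is fixed. The \emph{index} of $x\in Z$ is the step at which it is removed.

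\begin{lemma}\label{lem:indices}
Let $\Lambda=3n\ln m$. For each $r\ge0$, at most $\Lambda\kappa_P^r$ steps of the decomposition have $|I_j|=r$.
\end{lemma}

\begin{proof}
Each such step removes at least a $\kappa_P^{-r}/2$ fraction of what remains. If there are $t$ of them, then something remains before the last one, so $m^n\exp(-(t-1)\kappa_P^{-r}/2)\ge1$. Hence $t\le1+2\kappa_P^rn\ln m\le\Lambda\kappa_P^r$.
\end{proof}

On input $(x,y)\in X\times Y$, the players keep sets $Z_A\ni x$ and $Z_B\ni y$ and a partial assignment $\rho$, all known to both. They begin with $Z_A=X$, $Z_B=Y$ and $\rho=*^n$, and they lead rounds in turn, Alice first. A round led by Alice is as follows.
\begin{enumerate}
\item Alice announces the index $j$ of $x$ in the decomposition of $Z_A$ on $\free(\rho)$. The set $Z_A$ is replaced by the whole core $W_j$.
\item Bob replies with the gadget outputs of $\alpha_j$ and $y$ on $I_j$. These are added to $\rho$, and $Z_B$ is replaced by the set of its elements that give the same reply.
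\end{enumerate}
A round led by Bob is symmetric. The two sets only shrink, and $Z_A\times Z_B$ always agrees with $\rho$.

Let $k_A$ and $k_B$ be the total numbers of coordinates fixed in the rounds led by Alice and by Bob. The set $Z_P$ is constant on $k_P$ coordinates, so its density is at most $m^{-k_P}$. The run stops after the first round at which one of two things happens. If the leader $P$ has $k_P>d$, we say that $P$ \emph{overflows}. If the round is not the first one and it fixes no coordinates, we say that the run \emph{succeeds}. We identify a run with its sequence of announcements and replies.

\begin{lemma}\label{lem:runs}
The number of complete runs that end with given totals $k_A$ and $k_B$ is at most
\[
q^{(k_A+k_B+2)/4}\,q^{13k_A+32k_B}.
\]
\end{lemma}

\begin{proof}
Let $k=k_A+k_B$. Only the first and the last round can fix no coordinates. So there are at most $k+2$ rounds, and at most $4\cdot2^k$ possibilities for the sequence of the numbers of coordinates fixed in them. Given the earlier rounds, a round in which $P$ fixes $r$ coordinates has at most $\Lambda\kappa_P^r$ possible announcements by Lemma~\ref{lem:indices}, and at most $2^r$ possible replies. The number of runs is thus at most $4^{k+1}\Lambda^{k+2}\kappa_A^{k_A}\kappa_B^{k_B}$. Finally, $4\Lambda=576\,n\ln q\le q^{1/4}$.
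\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:route}]
Consider the runs in which player $P$ overflows with $k_P=k$. The other player has not overflowed, so that player's total is one of $0,\ldots,k-1$. By Lemma~\ref{lem:runs}, the number of these runs is at most
\[
k\,q^{(2k+1)/4}q^{45k}\le q^{46k}.
\]
In each of them the final set $Z_P$ has density at most $q^{-48k}$. Remove all these final sets from the inputs of $P$. Their total density is at most $\sum_{k>d}q^{-2k}\le2q^{-2d-2}$.

A successful run has $k_A,k_B\le d$, so the number of successful runs is at most
\[
(d+1)^2q^{(2d+2)/4}q^{45d}\le q^{48d+1}.
\]
Whenever a successful run ends with a set $Z_P$ of density less than $\theta$, remove that set from the inputs of $P$ as well. This costs each player density at most $q^{48d+1}\theta=q^{-2d-2}$.

Let $X'\times Y'$ be what remains. A player's input always lies in that player's current set. Hence on $X'\times Y'$ every run succeeds, and both of its final sets have density at least $\theta$. Send each reply together with the same player's next announcement; the last reply is empty and need not be sent. This gives an alternating protocol with at most $2d+2$ messages, whose leaves are successful runs. Label each leaf by its final $\rho$. The first two properties in the theorem follow.

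For the third, let $(x,y)\in T\cap(X'\times Y')$, and let $Z_A,Z_B,\rho$ be the final values in its run. The last round fixes nothing, so it changes neither $\rho$ nor the set of the player who led the preceding round. Therefore each of $Z_A$ and $Z_B$ is the core last announced by its owner. Both have slack $0$ on $\free(\rho)$, and $x$ and $y$ lie in their upper halves. It follows that
\[
\{x'\in Z_A:x'\preceq x\}\times\{y'\in Z_B:y'\preceq y\}
\]
is $\rho$-structured. It lies in $X\times Y$, and by~\eqref{eq:down} it lies in $T$.
\end{proof}

\subsection{A random submatrix of the gadget}\label{sec:safe}

Here we prove Lemma~\ref{lem:safe}. We first choose the submatrix so that its rows are nearly four-wise independent.

\begin{lemma}\label{lem:sample}
There are $u_1,\ldots,u_m\in\mathcal X$ and $v_1,\ldots,v_m\in\mathcal Y$ such that the matrix $G(a,a')=(-1)^{g(u_a,v_{a'})}$ satisfies
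\begin{equation}\label{eq:fourwise}
\Big|\frac1m\sum_{a'\in[m]}\prod_{a\in D}G(a,a')\Big|\le q^{-22}
\qquad\text{for all }D\subseteq[m]\text{ with }1\le|D|\le4 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu,\nu$ witness the discrepancy bound. For any functions $\phi,\psi$ with values $\pm1$, splitting into four rectangles gives
\[
\big|\E_{u\sim\mu,\,v\sim\nu}\,\phi(u)\psi(v)(-1)^{g(u,v)}\big|\le4\cdot2^{-\Delta}.
\]
Draw $u_1,\ldots,u_m$ independently from $\mu$, and let $c_D=\E_{v\sim\nu}\prod_{a\in D}(-1)^{g(u_a,v)}$. Fix all but one of the $u_a$ with $a\in D$. Take $\psi$ to be the product of the fixed factors, and $\phi$ to be the sign of $c_D$ as a function of the remaining $u_a$. This shows that $\E|c_D|\le4\cdot2^{-\Delta}$. There are at most $m^4$ sets $D$, so for some choice of the $u_a$ all of them satisfy
\[
|c_D|\le4m^42^{-\Delta}\le4q^{-23}\le q^{-22}/2 .
\]
Now draw $v_1,\ldots,v_m$ independently from $\nu$. By Hoeffding's inequality, the average in~\eqref{eq:fourwise} differs from $c_D$ by more than $q^{-22}/2$ with probability at most $2\exp(-q^4/8)<m^{-4}$. A union bound finishes the proof.
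\end{proof}

Fix this matrix, and write $G_K(x,y)=\prod_{i\in K}G(x_i,y_i)$. Call a function $\xi:[m]^K\to\mathbb R$ \emph{$\lambda$-spread} if $\sum_{x:\,x_L=\alpha}|\xi(x)|\le\lambda^{-|L|}$ for all $L\subseteq K$ and $\alpha\in[m]^L$. The case $L=\emptyset$ is included, and it says that $\sum_x|\xi(x)|\le1$.

\begin{lemma}\label{lem:bilinear}
If $\xi$ is $q^{11}$-spread and $\eta$ is $q^{30}$-spread, then
\[
\Big|\sum_{x,y\in[m]^K}\xi(x)\eta(y)G_K(x,y)\Big|\le(2/q)^{|K|}.
\]
\end{lemma}

\begin{proof}
Let $k=|K|$ and $H(y)=\sum_x\xi(x)G_K(x,y)$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\Big|\sum_y\eta(y)H(y)\Big|^4\le\sum_y|\eta(y)|H(y)^4\le q^{-30k}m^k\,\E H^4=q^{18k}\,\E H^4,
\end{equation}
where the expectation is over a uniform $y\in[m]^K$.

There are three ways to split $\{1,2,3,4\}$ into two pairs. Say that four symbols \emph{respect} such a pairing if the symbols within each pair are equal. If four symbols respect no pairing, then some symbol occurs an odd number of times, and~\eqref{eq:fourwise} applies to the product of the four rows. Hence
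\[
\E H^4\le\sum_{x^1,\ldots,x^4}\ \prod_{t=1}^4|\xi(x^t)|\ \prod_{i\in K}\Big(q^{-22}+\sum_{\pi}\mathbf 1\big[x^1_i,\ldots,x^4_i\text{ respect }\pi\big]\Big).
\]
Expand the last product into $4^k$ terms. In a given term, each coordinate $i$ either contributes $q^{-22}$, or prescribes the $i$th symbols of exactly two of the strings in terms of strings with smaller superscripts. Sum over $x^4,x^3,x^2,x^1$, in this order. Since $\xi$ is spread, every prescribed symbol contributes a factor $q^{-11}$. So each term is at most $q^{-22k}$, and the right side of~\eqref{eq:holder} is at most $(4/q^4)^k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:safe}]
We write the proof as if $X$ belonged to Alice. In the other case, exchange the two arguments of $G_K$. Let $x\in X$ and $y\in Y$ be uniform. Let $\sigma=\kappa_P/q$, where $P$ is the owner of $Y$, so that
\[
p_J(\beta):=\P(y_J=\beta)\le\sigma^{-|J|}\qquad\text{for }J\subseteq F,\ \beta\in[m]^J .
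\]
For disjoint $J,K\subseteq F$ with $K\ne\emptyset$, define a vector $f^x_{K,J}$, indexed by $\beta\in[m]^J$, by
\[
f^x_{K,J}(\beta)=\E_y\big[\mathbf 1[y_J=\beta]\,G_K(x,y)\big].
\]
It depends on $x$ only through $x_K$.

Fix $\beta$. The function $v\mapsto\sigma^{|J|}\P(y_K=v,\ y_J=\beta)$ is $\sigma$-spread. Pair it with the distribution of $x_K$, multiplied by the sign of $f^x_{K,J}(\beta)$. Whichever player owns $X$, Alice's function is $q^{11}$-spread and Bob's is $q^{30}$-spread. Lemma~\ref{lem:bilinear} therefore gives $\E_x|f^x_{K,J}(\beta)|\le\sigma^{-|J|}(2/q)^{|K|}$. Since also $|f^x_{K,J}(\beta)|\le p_J(\beta)$, we obtain
\[
\E_x\|f^x_{K,J}\|_2^2\le\sum_\beta p_J(\beta)\,\E_x|f^x_{K,J}(\beta)|\le\sigma^{-|J|}(2/q)^{|K|}.
\]
Consequently the quantity $\Phi(x)=\sum_{J,K}(\sqrt\sigma/n)^{|J|}\|f^x_{K,J}\|_2$ satisfies
\[
\E_x\Phi(x)\le(1+1/n)^n\Big(\big(1+\sqrt{2/q}\big)^n-1\Big)\le\frac14 .
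\]
So $\Phi(x)\le1/2$ for at least half of the elements of $X$. We show that each such $x$ is safe. For every $J\subseteq F$ it satisfies
\begin{equation}\label{eq:good}
\sum_{\emptyset\ne K\subseteq F\setminus J}\|f^x_{K,J}\|_2\le\tfrac12\,n^{|J|}\sigma^{-|J|/2}.
\end{equation}

Fix $I\subseteq F$ and $z\in\{0,1\}^I$, and let $\mathcal E$ be the event that the gadget outputs of $x$ and $y$ on $I$ equal $z$. Its indicator is $\prod_{i\in I}\frac12\big(1+(-1)^{z_i}G(x_i,y_i)\big)$. Hence, for $J\subseteq F\setminus I$,
\begin{equation}\label{eq:fourier}
\P(\mathcal E,\ y_J=\beta)=2^{-|I|}\Big(p_J(\beta)+\sum_{\emptyset\ne K\subseteq I}(-1)^{\sum_{i\in K}z_i}f^x_{K,J}(\beta)\Big).
\end{equation}
With $J=\emptyset$, \eqref{eq:good} and~\eqref{eq:fourier} give $\P(\mathcal E)\ge2^{-|I|-1}$. For $J\ne\emptyset$, the triangle inequality and the bound $\|p_J\|_2\le\sigma^{-|J|/2}$ then give
\[
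\sum_\beta\P(y_J=\beta\mid\mathcal E)^2\le4\big(1+\tfrac12n^{|J|}\big)^2\sigma^{-|J|}\le4(n^2/\sigma)^{|J|}.
\]
Call $\beta\in[m]^J$ \emph{heavy} if $\P(y_J=\beta\mid\mathcal E)>(q/(2\sigma))^{|J|}$. By the last display, the conditional probability that $y_J$ is heavy is at most $4(2n^2/q)^{|J|}$. The sum of this over all nonempty $J$ is at most $4\big((1+2n^2/q)^n-1\big)\le1/2$.

Let $Y'$ consist of those $y\in Y$ for which $\mathcal E$ holds and no $y_J$ with $\emptyset\ne J\subseteq F\setminus I$ is heavy. Then $|Y'|\ge2^{-|I|-2}|Y|$. For a uniform $y\in Y'$ and each such $J$, every value of $y_J$ has probability at most
\[
2\big(q/(2\sigma)\big)^{|J|}\le(q^2/\kappa_P)^{|J|}.
\]
Thus $Y'$ has slack $2$ on $F\setminus I$, and $x$ is safe. The last assertion of the lemma is the case $I=F$.
\end{proof}

\subsection{Explicit bounds for inner product}\label{sec:ip}

Let $\IP_b$ be the inner product modulo $2$ of two $b$-bit vectors. By Lindsey's lemma, its discrepancy under the uniform distribution is at most $2^{-b/2}$. Theorem~\ref{thm:main} and Lemma~\ref{lem:upper} therefore determine the size of the smallest dag up to a constant factor in the exponent.

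\begin{cor}\label{cor:ip}
For every search problem $S$ on $n\ge2$ bits and every $b\ge2C\log n$,
\[
2^{b\,w(S)/6000}\le\tri(S\circ\IP_b^n)\le\rect(S\circ\IP_b^n)\le2^{7b\,w(S)}.
\]
\end{cor}

We end with the standard translation to proof complexity. Let $\varphi$ be an unsatisfiable CNF formula on $n$ variables. The formula $\varphi\circ\IP_b$ has a block $(x_i,y_i)$ of $2b$ variables for each variable of $\varphi$. For every clause of $\varphi$, and every assignment to its blocks whose inner products falsify it, there is a clause forbidding that assignment.

A \emph{semantic cutting planes refutation} is a sequence of linear inequalities that ends with an unsatisfiable one. Each inequality either expresses a clause or follows, over $\{0,1\}$-valued variables, from at most two earlier ones. The assignments that violate an inequality form a triangle. So a refutation of $\varphi\circ\IP_b$ of length $s$ gives a dag of at most $s$ triangles for $S\circ\IP_b^n$, where $S$ asks for a falsified clause of $\varphi$.

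\begin{cor}\label{cor:cp}
If $\varphi$ has $n\ge2$ variables and resolution width $w$, and $b\ge2C\log n$, then every semantic cutting planes refutation of $\varphi\circ\IP_b$ has length at least $2^{bw/6000}$.
\end{cor}

In terms of the number $N=2bn$ of variables of the composed formula, this bound is $2^{\Omega(Nw/n)}$. For example, Tseitin formulas on cubic expanders are $3$-CNFs with $w=\Omega(n)$~\cite{BW}. With $b=\lceil2C\log n\rceil$ they give formulas with $N^{O(1)}$ clauses that require length $2^{\Omega(N)}$. Composing the same formulas with an index gadget on $\Omega(n)$ bits produces $N=\Omega(n^2)$ variables, and the resulting lower bound is at most $2^{O(\sqrt N\log N)}$.

\end{document}
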